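\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{The isomorphism type of the bounded cohomology\\
of a group with infinitely many ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\K}{\mathbf K}
\newcommand{\J}{\mathbf J}
\newcommand{\Sd}{\mathrm{Sd}\,}
\newcommand{\str}{\mathrm{str}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\qed}{\hspace*{\fill} q.e.d.\medskip}

\begin{document}
\maketitle

\begin{abstract}
We determine the real bounded cohomology of every finitely generated group with
infinitely many ends, in all degrees, up to isomorphism of seminormed spaces.
The same answer holds for the countable amalgamated free products and HNN
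extensions studied by Fujiwara, and for all countable acylindrically hyperbolic
groups. In degree two it is Johnson's universal dual Banach space. In every
higher degree it is the third bounded simplicial cohomology of the disjoint
union of all finite simplicial complexes.
\end{abstract}

\noindent{\bf Contents}

\noindent \S 1 Introduction

\noindent \S 2 Retracts and the complex $\K$

\noindent \S 3 Bounded cochains of a hyperbolized complex

\noindent \S 4 Choice of means for a surjection

\noindent \S 5 Choice of words for $A*_CB$ and $A*_C\varphi$

\noindent \S 6 Bounded cochains of $A*_CB$ and $A*_C\varphi$

\noindent \S 7 Proofs of Th 1, 2 and Cor 1, 2

\noindent \S 8 Change of degree and proof of Th 3

\section{Introduction}

The theory of bounded cohomology grew out of work of B.E. Johnson, F. Trauber
and M. Gromov; see \cite{G}, \cite{Fr}. We shall use it for $\Delta$-complexes
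as well as for groups. Let $X$ be a $\Delta$-complex, with set of $n$-simplices
$X_n$ and face maps $d_i$. Put
$$C^n_b(X)=\ell^\infty(X_n;\R),\qquad
\delta c(\sigma)=\sum_i(-1)^ic(d_i\sigma).$$
We write $Z^n_b(X)$ for the cocycles and $H^n_b(X)$ for the cohomology, with
the quotient seminorm. These spaces depend on the simplices of $X$ and not
merely on its topology. A simplicial complex becomes a $\Delta$-complex when its
vertices are ordered. A group or monoid $G$ is identified with its bar
construction, whose set of $n$-simplices is $G^n$. Then $H^n_b(G)$ is the usual
bounded cohomology of $G$ with real coefficients. An {\it isomorphism} of
seminormed spaces is a linear bijection which is bounded in both directions.

R. Brooks \cite{B} found infinitely many independent classes in $H^2_b(F_2)$,
where $F_2$ is free of rank two. K. Fujiwara \cite{F} mapped $\ell^1$
injectively into $H^2_b(G)$ for most amalgamated free products and HNN
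extensions $G$, and for all finitely generated groups with infinitely many ends.
Infinite dimensionality is also known for non-elementary hyperbolic groups
\cite{EF} and for acylindrically hyperbolic groups \cite{BF}, \cite{HO}.
R.I. Grigorchuk \cite{Gr} expanded the classes of $H^2_b(F_2)$ in series of
counting functions, and P. Rolli \cite{R} embedded $\ell^\infty$ in this space.
T. Soma \cite{So1}, \cite{So2} proved that $H^3_b(F_2)$ is infinite dimensional
and not Hausdorff. Both facts extend to acylindrically hyperbolic groups
\cite{FPS}, \cite{FFPS}. For the problem in higher degrees see \cite{FLM},
\cite{Bra}. To our knowledge, the isomorphism type of these spaces has not been
determined before, even for $H^2_b(F_2)$.

Two objects appear in the answer. Let $\K$ be the disjoint union of countably
infinitely many copies of every finite connected simplicial complex. Thus
$H^n_b(\K)$ consists of the uniformly bounded families of $n$-cocycles on finite
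complexes, modulo the families with uniformly bounded primitives. Next, let
$E_1,E_2,\dots$ list the linear subspaces of the spaces $\ell^\infty_m$, $m\ge1$,
which are defined by rational equations, each repeated infinitely often. Put
$$\J=\Big(\bigoplus_k E_k\Big)_{\ell^\infty}.$$
This is the universal dual space of W.B. Johnson \cite{J}.

Let $\mathcal F$ be the class of countable groups which have a quotient,
possibly the group itself, of one of the following kinds.

\noindent (a) $A*_CB$ with $|C\backslash A/C|\ge3$ and $|B/C|\ge2$.

\noindent (b) $A*_C\varphi$ with $|A/C|\ge2$ and $|A/\varphi(C)|\ge2$.

\noindent (c) An acylindrically hyperbolic group.

\noindent
The conditions in (a) and (b) are those of \cite{F}. Our first result describes
the cochain complex itself.

\begin{Th}
Let $G\in\mathcal F$ and $d\ge3$. The two complexes of Banach spaces
$$C^2_b(G)\to C^3_b(G)\to\dots\to C^d_b(G),\qquad
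C^2_b(\K)\to C^3_b(\K)\to\dots\to C^d_b(\K)$$
are isomorphic.
\end{Th}

\noindent
{\it Example}. By Stallings' theorem \cite{S}, a finitely generated group with
infinitely many ends acts non-elementarily on a tree with finite edge
stabilizers, so it is of kind (c). The class $\mathcal F$ also contains
non-elementary hyperbolic groups, mapping class groups of closed surfaces of
positive genus, $\mathrm{Out}(F_n)$ for $n\ge2$ (see \cite{O}), and finitely
generated non-abelian right-angled Artin groups.

\medskip
In degree two we obtain:

\begin{Th}
If $G\in\mathcal F$, then $H^2_b(G)$ is isomorphic to $\J$.
\end{Th}

\begin{Cor}
Let $G\in\mathcal F$, let $n\ge2$, and let $E$ be a separable Banach space.
There are bounded linear maps $E^*\to H^n_b(G)\to E^*$ whose composition is the
identity.
\end{Cor}

\begin{Cor}
If $G\in\mathcal F$, then $H^2_b(G)$ fails the approximation property. In
particular it is not isomorphic to $\ell^\infty$, nor to the space of continuous
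functions on any compact Hausdorff space.
\end{Cor}

\noindent
{\it Remark}. The space $H^2_b(F_2)$ is the space of homogeneous quasi
homomorphisms modulo homomorphisms. By Cor 2, no choice of counting functions
identifies it with the bounded sequences of coefficients, with the defect
comparable to the supremum norm.

\medskip
In the remaining degrees the answer does not even depend on the degree.

\begin{Th}
If $G\in\mathcal F$ and $n\ge3$, then $H^n_b(G)$ is isomorphic to $H^3_b(\K)$.
In particular $H^3_b(F_2)\cong H^4_b(F_2)\cong H^5_b(F_2)\cong\cdots$.
\end{Th}

\noindent
{\it Remark}. (1) The isomorphisms are not canonical. We do not claim that they
are isometric or that they respect cup products.

\noindent
(2) We show that each complex in Th 1 is a retract of the other, and then apply
the decomposition method of A. Pe\l czy\'nski \cite{P}. One retraction is a limit
along an ultrafilter, in the spirit of \cite{J}. The other has three steps.
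Strict hyperbolization \cite{CD} and Gromov's straightening of simplices carry
the cochains of $\K$ to a countable group $\Gamma$ (\S 3). Means carry them
faithfully from $\Gamma$ to a free monoid (\S 4). Finally they are extended from
the free monoid to $G$ (\S\S 5, 6). For this we replace the number of
occurrences of a word, used in \cite{F}, by an ordered product in $\Gamma$, and
we use the aligned chains of M. Bucher and N. Monod \cite{BuM}. Kind (c) relies
in addition on \cite{DGO} and \cite{FPS}.

\medskip
It was conjectured in \cite{F} that $H^2_b(G)$ is always zero or infinite
dimensional. Cocompact lattices in simple Hermitian groups of higher rank are
counterexamples \cite{BM}. Outside $\mathcal F$ we expect no restriction at all.

\medskip\noindent
{\it Conjecture}. The dual of every separable Banach space is isomorphic to
$H^2_b(G)$ for some finitely generated group $G$.

\section{Retracts and the complex $\K$}

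We write $C_b^{[k,l]}(X)$ for the complex $C_b^k(X)\to\dots\to C_b^l(X)$.
A {\it morphism} between finite complexes of Banach spaces is a sequence of
bounded operators commuting with the differentials. We call $V$ a {\it retract}
of $U$ if there are morphisms $V\to U\to V$ whose composition is the identity.
In that case $U\cong V\oplus V'$, where $V'$ is the kernel of the second
morphism. The complex of bounded sequences in $U$ is denoted by
$\ell^\infty(U)$. Since $\K$ is a disjoint union of infinitely many copies of
itself,
\begin{equation}\label{self}
\ell^\infty\big(C_b^{[k,l]}(\K)\big)\cong C_b^{[k,l]}(\K).
\end{equation}

\begin{Lemma}[Pe\l czy\'nski, \cite{P}]\label{pel}
Suppose $U\cong\ell^\infty(U)$. If each of $U$, $V$ is a retract of the other,
then $U\cong V$.
\end{Lemma}

\pf Write $U\cong V\oplus V'$ and $V\cong U\oplus U'$. Then
$$U\cong\ell^\infty(V)\oplus\ell^\infty(V')
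\cong V\oplus\ell^\infty(V)\oplus\ell^\infty(V')\cong V\oplus U.$$
Since $U\cong U\oplus U$, we also have
$V\cong U\oplus U\oplus U'\cong U\oplus V$. \qed

From now on an arbitrary integer $d\ge3$ is fixed. For $\Delta$-complexes
$X,Y$, write $X\preceq Y$ if there are morphisms
$$\alpha:C_b^{[2,d]}(X)\to C_b^{[2,d]}(Y),\qquad
\beta:C_b^{[1,d]}(Y)\to C_b^{[1,d]}(X)$$
such that $\beta\alpha$ is the identity. This relation is transitive. We require
$\beta$ in degree one so that it induces a map on $H^2_b$.

\begin{Lemma}\label{sd}
$X\preceq\Sd X$, where $\Sd X$ is the barycentric subdivision.
\end{Lemma}

\pf The subdivision operator sends an $n$-simplex to a signed sum of $(n+1)!$
simplices. The last vertex map sends a flag of faces to the simplex spanned by
their last vertices, or to zero if two of these positions coincide. Both are
chain maps, and the second is a left inverse of the first. Their duals are
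$\beta$ and $\alpha$. \qed

\begin{Prop}\label{upper}
$X\preceq\K$ for every countable $\Delta$-complex $X$.
\end{Prop}

\pf The second barycentric subdivision of a $\Delta$-complex is simplicial. By
Lemma \ref{sd} we may therefore assume that $X$ is simplicial. Exhaust it by
finite subcomplexes $K_1\subset K_2\subset\cdots$, and choose disjoint copies of
the $K_j$ in $\K$, each a union of components. Let $\alpha c$ be the restriction
of $c$ on the copy of each $K_j$, and zero elsewhere. Let $\beta c(\sigma)$ be
the limit, along a fixed free ultrafilter, of the value of $c$ on the copy of
$\sigma$ in $K_j$. Both maps commute with $\delta$, and $\beta\alpha=1$. \qed

For a group $\Gamma$ we also view $C^n_b(\Gamma)$ as the space of bounded
$\Gamma$-invariant functions on $\Gamma^{n+1}$. The simplex $(g_1,\dots,g_n)$
corresponds to the tuple $(1,g_1,g_1g_2,\dots,g_1\cdots g_n)$. A cochain is
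{\it alternating} if it is so as a function on $\Gamma^{n+1}$. Antisymmetrization
has norm one and commutes with $\delta$.

\section{Bounded cochains of a hyperbolized complex}

This section moves the cochains of $\K$ into a group.

\begin{Prop}\label{hyp}
There is a countable group $\Gamma$ with $\K\preceq\Gamma$, and the morphism
$\alpha$ can be chosen to take its values in the alternating cochains.
\end{Prop}

We use the strict hyperbolization theorem of R. Charney and M. Davis
\cite[\S\S 6, 7]{CD}, whose first stage is Gromov's construction \cite{DJ}.
It provides a finite complex $Z$ made of geodesic hyperbolic simplices, a
subcomplex $Z_\tau$ for each face $\tau$ of $\Delta^d$, and a map
$f:Z\to\Delta^d$ with $f(Z_\tau)\subset\tau$. The $Z_\tau$ intersect as the faces
do, and the following statements hold.

\noindent
(i) $Z_\tau$ is a compact oriented manifold of dimension $\dim\tau$, with
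$\partial[Z_\tau]=\sum_i(-1)^i[Z_{d_i\tau}]$. The maps
$f:(Z_\tau,\partial Z_\tau)\to(\tau,\partial\tau)$ all have the same degree
$e\ne0$.

\noindent
(ii) Let $K$ be the barycentric subdivision of a finite simplicial complex of
dimension at most $d$. Map $K$ to $\Delta^d$ by sending the barycenter of each
$k$-simplex to the $k$th vertex. Replace every simplex $\sigma$ of $K$ by a copy
$Z_\sigma$ of $Z_\tau$, where $\tau$ is the image of $\sigma$. The resulting
complex $P_K$ is locally CAT$(-1)$.

After subdividing $Z$ and taking a simplicial approximation, we may assume that
$f$ is simplicial and that all the $P_K$ are simplicial complexes.

\begin{Lemma}\label{cd}
$\K\preceq P$, where $P$ is a countable disjoint union of finite locally
{\rm CAT}$(-1)$ simplicial complexes, made of hyperbolic simplices of finitely
many isometry types.
\end{Lemma}

\pf Only the $d$-skeleton of $\K$ matters. By Lemma \ref{sd} we may replace each
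of its components by its barycentric subdivision $K$. Let $P$ be the union of
the $P_K$. The copies of $f$ form a simplicial map $P_K\to K$. By (i), the
formula $\sigma\mapsto e^{-1}[Z_\sigma]$ defines a chain map which is a right
inverse of $f_*$. The $\ell^1$-norms of these chain maps are bounded in terms of
$Z$ alone. Take their duals. \qed

Identify all the vertices of $P$ to a single point. Let $\Gamma$ be the
fundamental group of the quotient, and $Y$ its universal cover. The space $Y$
consists of copies of the universal covers of the components of $P$, glued at
vertices in the pattern of a tree. Hence it is a CAT$(-1)$ simplicial complex
\cite[II.5, II.11]{BH}, and each finite subset of $Y$ lies in a convex locally
finite subcomplex. The countable group $\Gamma$ acts simply transitively on the
vertices of $Y$, which we identify with $\Gamma$. The orbits of simplices of
positive dimension correspond to the simplices of positive dimension of $P$.

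Every closed simplex of $Y$ is convex and isometrically embedded. Indeed, a
segment in the interior of a maximal simplex is a local geodesic of $Y$, hence a
geodesic, and the general case follows by taking limits.

Define the {\it straight simplex} $\str(x_0,\dots,x_n):\Delta^n\to Y$
inductively as the geodesic cone with apex $x_0$ over $\str(x_1,\dots,x_n)$,
each geodesic being run at constant speed. It is a Lipschitz map into a finite
subcomplex, and its faces are the straight simplices of the subtuples.

A Lipschitz map $s$ from a Euclidean domain to a finite subcomplex has almost
everywhere a derivative which is tangent to the open simplex containing the
image point. So $s$ pulls the metric back to a quadratic form $q$ almost
everywhere. Its {\it volume} is $\int\sqrt{\det q}$. The next estimate is the
classical one of \cite{G}; we include the proof for our singular space.

\begin{Lemma}\label{vol}
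A straight simplex of dimension at least two has volume at most $\pi$.
\end{Lemma}

\pf Let $s$ be a straight simplex of dimension $k\ge1$ with form $q$, and let
$p\in Y$. Put $r(x)=\dist(p,s(x))$ and $q^\perp=q-dr^2$, so that
$0\le q^\perp\le q$. Parametrize the cone over $s$ by the pairs $(x,t)$, where
$t\in[0,r(x)]$ is the distance from $p$. Apply the CAT$(-1)$ inequality to the
triangle $p,s(x),s(x')$ and let $x'\to x$. It shows that the form of the cone is
almost everywhere at most
$$dt^2+\Big(\frac{\sinh t}{\sinh r}\Big)^2q^\perp .$$
Since $\int_0^r\sinh^kt\,dt\le\frac1k\sinh^kr$, the cone has volume at most
$\frac1k\int\sqrt{\det q^\perp}$. For $k\ge2$ this is at most the volume of $s$.

It remains to treat $k=1$. Give the geodesic $s$ unit speed, with $s(0)$ its
closest point to $p$. If $s(0)=p$, then $q^\perp=0$. Otherwise, in the comparison
triangle for $p,s(0),s(u)$, the angle at $s(0)$ is at least $\pi/2$. So the angle
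$\theta$ at $s(u)$ is acute and $\sin\theta\le1/\cosh u$. Comparison gives
$|r'(u)|\ge\cos\theta$ wherever the derivative exists. Thus
$$\int\sqrt{1-r'(u)^2}\,du\le\int_{-\infty}^\infty\frac{du}{\cosh u}=\pi .$$
\qed

\noindent{\it Proof of Proposition \ref{hyp}}.
By Lemma \ref{cd} it is enough to compare $P$ with $\Gamma$. Let $\lambda_v$ be
the barycentric coordinates on $Y$, defined in each simplex by means of the
hyperboloid model. Lift $c\in C^n_b(P)$, $n\ge2$, to $Y$ and take its Whitney
form \cite{W},
$$W(c)=n!\sum_{\sigma=[v_0,\dots,v_n]}c(\sigma)\sum_i(-1)^i\lambda_{v_i}\,
d\lambda_{v_0}\wedge\dots\wedge\widehat{d\lambda_{v_i}}\wedge\dots\wedge
d\lambda_{v_n}.$$
On each simplex $dW(c)=W(\delta c)$, and $\int_\sigma W(c)=c(\sigma)$. As there
are finitely many isometry types of simplices, the pointwise norm of $W(c)$ is at
most a fixed multiple of $\|c\|$. On a finite subcomplex $W(c)$ is a polynomial
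form in the Lipschitz functions $\lambda_v$, so Stokes' formula holds on straight
simplices. By Lemma \ref{vol},
$$(g_0,\dots,g_n)\longmapsto\int_{\str(g_0,\dots,g_n)}W(c)$$
is a bounded invariant cochain. Let $\alpha c$ be its antisymmetrization. Then
$\alpha$ is a morphism.

For $n\ge1$ and $u\in C^n_b(\Gamma)$, put $\beta u(\sigma)=u(g_0,\dots,g_n)$,
where $g_0,\dots,g_n$ are the ordered vertices of a lift $\tilde\sigma$ of
$\sigma$. This is a morphism too. Since $\tilde\sigma$ is convex, the straight
simplex on any ordering of its vertices is a parametrization of $\tilde\sigma$,
whose degree is the sign of the ordering. Hence $\beta\alpha c(\sigma)=c(\sigma)$.
\qed

\section{Choice of means for a surjection}

The next tool concerns pulling back along a surjection. For surjections of
groups, the injectivity of the pull-back on $H^2_b$ is due to A. Bouarich
\cite{Bo}. We need a left inverse on cochains, and we need it for monoids. The
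ingredients are the Arens product \cite{A} and a classical property of minimal
ideals in compact affine semigroups \cite{BJM}.

\begin{Prop}\label{mean}
Let $\rho:S\to\Gamma$ be a surjective homomorphism from a monoid to a group.
There is a cochain map $w^*:C_b^*(S)\to C_b^*(\Gamma)$ of norm one in each degree
such that $w^*\rho^*=1$.
\end{Prop}

For $g\in\Gamma$, let $M_g$ be the set of means on $\ell^\infty(S)$ which give
mass one to $\rho^{-1}(g)$. It is non-empty, convex and weak* compact. We write
$\mu_x$ for the mean $\mu$ applied in the variable $x$, and we multiply means by
$$(\mu\nu)(f)=\mu_x\nu_y f(xy),$$
where the inner mean is applied first. This product is associative, and
$M_gM_h\subset M_{gh}$. For fixed $\nu$, the map $\mu\mapsto\mu\nu$ is affine and
weak* continuous.

\begin{Lemma}\label{idem}
There is $e\in M_1$ such that $ee=e$ and $e\mu e=e$ for all $\mu\in M_1$.
\end{Lemma}

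\pf By Zorn's lemma, $M_1$ has a minimal non-empty compact convex left ideal $L$.
Let $a\in L$. The continuous affine map $x\mapsto xa$ sends $L$ to itself, so it
has a fixed point by the Markov--Kakutani theorem. Its fixed points form a
compact convex left ideal. Therefore $xa=x$ for all $x,a\in L$. Any $e\in L$ will
do, since $\mu e\in L$. \qed

\begin{Lemma}\label{sect}
There are means $w(g)\in M_g$ with $w(g)w(h)=w(gh)$ for all $g,h\in\Gamma$.
\end{Lemma}

\pf Let $\mu,\mu'\in M_g$, and choose $\nu\in M_{g^{-1}}$. Both $\nu e\mu'$ and
$\mu e\nu$ belong to $M_1$. By Lemma \ref{idem},
$$e\mu e=e\mu\,(e\nu e\mu'e)=(e\mu e\nu e)\,\mu'e=e\mu'e .$$
So $eM_ge$ consists of a single mean, which we call $w(g)$. The product
$w(g)w(h)$ lies in $eM_{gh}e$. \qed

\noindent{\it Proof of Proposition \ref{mean}}.
Put
$$w^*f(g_1,\dots,g_n)=w(g_1)_{x_1}\cdots w(g_n)_{x_n}\,f(x_1,\dots,x_n).$$
Consider the term of $\delta f$ in which two adjacent variables occur through
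their product $x_ix_{i+1}$. Averaging over $x_{i+1}$ and then over $x_i$ applies
the mean $w(g_i)w(g_{i+1})=w(g_ig_{i+1})$. In the first and last terms, one of
the means is applied to a constant. Hence $w^*\delta=\delta w^*$. Since
$w(g)\in M_g$, we have $w^*\rho^*=1$. \qed

In particular, if a group $G'$ maps onto $G$, then $G\preceq G'$.

\section{Choice of words for $A*_CB$ and $A*_C\varphi$}

Let $G$ be of kind (a) or (b), and let $T$ be its Bass--Serre tree. We are going
to specify an integer $r$ and a $G$-invariant set $\mathcal B$ of unoriented
segments of length $2r$ in $T$. A {\it bead} of a segment $I$ is the midpoint of
a subsegment of $I$ which belongs to $\mathcal B$. The words below are modelled
on those in \S\S 4 and 7 of \cite{F}.

\begin{Lemma}\label{bead}
One can choose $r$, $\mathcal B$, a vertex $o$ and elements $u_n,v_n\in G$,
$n\ge1$, with the following property. Let
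$g=u_{n_1}v_{n_2}u_{n_3}\cdots$ be an alternating product of $m$ factors, and let
$o_j$ be the image of $o$ under the product of the first $j$ factors. Then
$o_0,\dots,o_m$ lie in this order on $[o,go]$, $\dist(o_{j-1},o_j)=rn_j$, and the
beads of $[o,go]$ are exactly $o_1,\dots,o_{m-1}$.
\end{Lemma}

\pf In case (a), a geodesic which crosses an $A$-vertex from the edge $gC$ to the
edge $g'C$ has the {\it type} $Cg^{-1}g'C$ there. Let $r=2$. Let $\mathcal B$
consist of the segments of length four, centered at a $B$-vertex, which have
different types at their two $A$-vertices. Reversal inverts both types, so the
condition does not depend on the orientation. Choose $a_1,a_2\in A\setminus C$ in
different double cosets, and $b\in B\setminus C$. Put $o=B$, $u_n=(a_1b)^n$ and
$v_n=(a_2b)^n$. The path traced by $g$ does not backtrack, and its type changes
exactly at $o_1,\dots,o_{m-1}$.

In case (b), let $t$ be the stable letter, with $tct^{-1}=\varphi(c)$. Orient the
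edges from $gA$ to $gtA$. Let $r=1$. Let $\mathcal B$ consist of the segments of
length two whose edges both point to the midpoint, or both point away from it.
Choose $a\in A\setminus C$ and $a'\in A\setminus\varphi(C)$. Put $o=A$,
$u_n=t^na$ and $v_n=t^{-n}a'$. The path traced by $g$ does not backtrack, and the
orientation of its edges changes exactly at $o_1,\dots,o_{m-1}$. \qed

Fix an integer $R\ge2$ and put $m_i=R+2i$. Let $S$ be the free monoid on
$s_1,s_2,\dots$. Define a homomorphism $\iota:S\to G$ by
$$\iota(s_i)=u_1\,v_{m_i}\,u_{m_i+1}\,v_1 .$$
An oriented segment is a {\it marker with label $s_i$} if it has length
$r(2m_i+3)$ and exactly three beads, at distances $r$, $r(m_i+1)$ and
$r(2m_i+2)$ from its initial point. The reversed segment is a marker with label
$s_i^{-1}$. The length and the position of the middle bead determine the label.
Markers and their labels are preserved by $G$. The markers {\it of} an oriented
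segment are the markers contained in it, with the induced orientation.

\begin{Lemma}\label{mark}
{\rm (1)} The markers of an oriented segment $I$ can be listed as
$J_1,\dots,J_N$ so that both their initial points and their terminal points
strictly increase along $I$.

\noindent
{\rm (2)} A vertex is interior to at most four markers of $I$.

\noindent
{\rm (3)} If $x=s_{i_1}\cdots s_{i_k}$, then $[o,\iota(x)o]$ has exactly $k$
markers. The $j$th one goes from $\iota(s_{i_1}\cdots s_{i_{j-1}})o$ to
$\iota(s_{i_1}\cdots s_{i_j})o$, and its label is $s_{i_j}$.
\end{Lemma}

\pf The three beads of a marker are consecutive beads of $I$. The marker begins
at distance $r$ before the first and ends at distance $r$ after the last. This
gives (1).

The middle bead of a marker is at distance more than $r$ from every other bead
of $I$. Hence, if $J_k$ has a vertex $y$ in its interior, at most one marker has
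its middle bead between $y$ (inclusive) and the middle bead of $J_k$ (exclusive).
So at most two such $J_k$ have their middle bead on each side of $y$. This gives
(2).

For (3), Lemma \ref{bead} shows that the successive distances between beads are
$$rm_{i_1},\ r(m_{i_1}+1),\ r,\ r,\ rm_{i_2},\ r(m_{i_2}+1),\ r,\ r,\ \dots .$$
A marker requires two consecutive distances greater than $r$. \qed

\section{Bounded cochains of $A*_CB$ and $A*_C\varphi$}

We now use the markers to extend cochains.

\begin{Prop}\label{ext}
Let $G$ be of kind {\rm (a)}, {\rm (b)} or {\rm (c)}. Let $S$ be the free monoid
on $s_1,s_2,\dots$, and $\rho:S\to\Gamma$ a homomorphism to a group. There are a
homomorphism $\iota:S\to G$ and a morphism $\Theta$ from the alternating cochains
in $C_b^{[2,d]}(\Gamma)$ to $C_b^{[2,d]}(G)$, such that $\iota^*\Theta=\rho^*$.
\end{Prop}

Until the end of the proof, $G$ is of kind (a) or (b), with the notation of \S 5.
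Chains are real oriented simplicial chains with the $\ell^1$-norm. Thus a
simplex changes sign under an odd permutation and is zero if a vertex is
repeated. A set of vertices of $T$ is {\it aligned} if it lies on a segment. The
first lemma is due to Bucher and Monod \cite{BuM}; here is a short proof.

\begin{Lemma}\label{align}
There is a $G$-equivariant chain map $\Psi$, bounded in each degree, from the
chains of the full simplex on the vertices of $T$ to the aligned chains. It fixes
every aligned simplex, and $\Psi(\sigma)$ is supported in the convex hull of
$\sigma$.
\end{Lemma}

\pf For an $n$-simplex $\sigma$, let $V_\sigma$ consist of its vertices and the
branch points of their convex hull. Then $|V_\sigma|\le2n+1$. Let
$\mathcal A(\sigma)$ be the simplicial complex of the aligned subsets of
$V_\sigma$. It contains $\mathcal A(\tau)$ for every face $\tau$.

This complex is contractible. Indeed, let $x$ be a leaf of the hull and $x'$ the
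nearest other point of $V_\sigma$. Adding $x'$ to an aligned subset containing
$x$ leaves it aligned. So the link of $x$ is a cone, and we may delete $x$. The
remaining set still contains the branch points of its hull, and we continue.

Let $\Psi$ fix the vertices. Inductively, let $\Psi(\sigma)$ be the chain of
$\mathcal A(\sigma)$ of least Euclidean norm among those with boundary
$\Psi(\partial\sigma)$. It is unique, so $\Psi$ is equivariant. In each degree
only finitely many isomorphism types of $\mathcal A(\sigma)$ occur, so $\Psi$ is
bounded. If $\sigma$ is aligned, then $\mathcal A(\sigma)$ is the simplex
$\sigma$, and induction gives $\Psi(\sigma)=\sigma$. \qed

Let $I$ be an oriented segment with markers $J_1,\dots,J_N$. Let
$\gamma_k\in\Gamma$ be the value under $\rho$ of the label of $J_k$, where
$s_i^{-1}$ has the value $\rho(s_i)^{-1}$. Put $p_0=1$ and
$p_k=\gamma_1\cdots\gamma_k$. Let $D_*(I)$ be the chain complex of the full
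simplex on $\{0,\dots,N\}$. An alternating cochain $c$ of $\Gamma$ is evaluated
on $D_n(I)$ by
$$\langle c,[k_0,\dots,k_n]\rangle=c(p_{k_0},\dots,p_{k_n}).$$
The edges $[k-1,k]$ are called {\it elementary}. They form a path, so a cycle
made of elementary edges is zero.

Reversal of $I$ is accounted for by $k\mapsto N-k$. If $I'\subset I$, the markers
of $I'$ are consecutive markers of $I$ by Lemma \ref{mark}(1). This identifies
$D_n(I')$ with a subspace of $D_n(I)$ for $n\ge1$; the subspace is zero if $I'$
has no marker. These identifications preserve elementary edges and commute with
the boundary in degrees at least two. They also preserve evaluation, because $c$
is $\Gamma$-invariant.

\begin{Lemma}\label{read}
To each oriented aligned simplex $\sigma$ of dimension $n\ge1$, spanning a
segment $I$, one can assign $G$-equivariantly a chain $\Phi(\sigma)\in D_n(I)$,
with $\Phi(-\sigma)=-\Phi(\sigma)$, so that the following hold.

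\noindent
{\rm (1)} The norm of $\Phi(\sigma)$ is bounded in terms of $n$.

\noindent
{\rm (2)} $\partial\Phi(\sigma)=\Phi(\partial\sigma)$ if $n\ge3$.

\noindent
{\rm (3)} Let $\sigma=[x_0,\dots,x_n]$, in the order of $I$. If no $x_j$ is
interior to a marker of $I$, then $\Phi(\sigma)=[k_0,\dots,k_n]$, where $k_j$ is
the number of markers between $x_0$ and $x_j$.
\end{Lemma}

\pf List the vertices of $\sigma$ in the order of $I$. For $n=1$ put
$\Phi(\sigma)=[0,N]$. For $n\ge2$ we define a cycle $z(\sigma)\in D_{n-1}(I)$ and
put
$$\Phi(\sigma)=\tfrac12\big(0*z(\sigma)+N*z(\sigma)\big),$$
where $k*$ is the cone from the vertex $k$. Then
$\partial\Phi(\sigma)=z(\sigma)$.

Let $n=2$. Suppose that $k$ markers lie between $x_0$ and $x_1$, and $N-l$
between $x_1$ and $x_2$. The other markers have $x_1$ in their interior, so
$0\le l-k\le4$ by Lemma \ref{mark}(2). We have
$\Phi(\partial\sigma)=[0,k]+[l,N]-[0,N]$. Put
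$$z(\sigma)=\Phi(\partial\sigma)+\sum_{j=k+1}^l[j-1,j].$$
This is a cycle of norm at most seven.

For $n\ge3$ put $z(\sigma)=\Phi(\partial\sigma)$. If $n=3$, then
$\partial z(\sigma)$ differs from $\Phi(\partial\partial\sigma)=0$ by a
combination of elementary edges. Being a cycle, it is zero. If $n\ge4$, then
$\partial z(\sigma)=\Phi(\partial\partial\sigma)=0$ directly.

The construction is equivariant and is symmetric under reversal of $I$, so it is
well defined on oriented simplices. Statements (1) and (2) follow by induction.
In the situation of (3), induction gives $z(\sigma)=\partial[k_0,\dots,k_n]$,
with $k_0=0$ and $k_n=N$. Both cones are then equal to $[k_0,\dots,k_n]$. \qed

\noindent{\it Proof of Proposition \ref{ext}}.
For kinds (a) and (b), put
$$\Theta c(g_0,\dots,g_n)=\big\langle c,\Phi\Psi[g_0o,\dots,g_no]\big\rangle,
\qquad n\ge2,$$
where the evaluation is made separately for each aligned simplex. By Lemmas
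\ref{align} and \ref{read}, $\Theta c$ is bounded, invariant and alternating, and
$\Theta$ is a morphism. For $x_1,\dots,x_n\in S$, the points
$\iota(x_1\cdots x_j)o$, $0\le j\le n$, are aligned. Lemmas \ref{mark}(3) and
\ref{read}(3) show that the value of $\Theta c$ on the corresponding tuple is
$$c\big(1,\rho(x_1),\dots,\rho(x_1\cdots x_n)\big).$$
(If some $x_j$ is the empty word, both sides vanish.) Thus
$\iota^*\Theta=\rho^*$. Note also that every marker is longer than $R$, so
\begin{equation}\label{small}
\Theta c(g_0,\dots,g_n)=0\quad\text{if }\dist(g_io,g_jo)\le R\text{ for all }i,j.
\end{equation}

Now let $G$ be of kind (c). By \cite[Theorem 2.24]{DGO} and \cite{O}, $G$ has a
hyperbolically embedded subgroup $H=F_2\times Q$ with $Q$ finite. We apply the
extension theorem of R. Frigerio, M.B. Pozzetti and A. Sisto
\cite[Theorem 4.2]{FPS}. It gives a finite set $D\subset H$ and, for
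$2\le n\le d$, linear maps $\mathcal E$ from alternating invariant $n$-cochains
of $H$ to those of $G$, with $\|\mathcal E\psi\|\le n(n-1)\|\psi\|$. Moreover
$\|(\mathcal E\psi)|_H-\psi\|$ and
$\|\delta\mathcal E\psi-\mathcal E\delta\psi\|$ are at most constant multiples of
$$\kappa(\psi)=\max\{|\psi(h_0,\dots,h_n)|:\ h_i^{-1}h_j\in D
\text{ for all }i,j\}.$$
The group $F_2$ is of kind (b), as the HNN extension of $\Z$ over the trivial
group. Construct $\iota$ and $\Theta$ for $F_2$, taking $R$ larger than the
displacement of $o$ by the projection of any element of $D$. Let $\psi$ be the
pull-back of $\Theta c$ to $H$. By (\ref{small}), $\kappa(\psi)=0$. Hence
$c\mapsto\mathcal E\psi$ is a morphism and $(\mathcal E\psi)|_H=\psi$. This
morphism and the homomorphism $\iota:S\to F_2\subset G$ are as required. \qed

\section{Proofs of Th 1, 2 and Cor 1, 2}

\begin{Prop}\label{lower}
$X\preceq G$ for every countable $\Delta$-complex $X$ and every $G\in\mathcal F$.
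\end{Prop}

\pf By Proposition \ref{upper} we may take $X=\K$. By the last sentence of \S 4
we may assume that $G$ itself is of kind (a), (b) or (c). Let
$\Gamma,\alpha,\beta$ be as in Proposition \ref{hyp}. Choose a surjection
$\rho:S\to\Gamma$ from the free monoid on $s_1,s_2,\dots$. Take $w^*$ from
Proposition \ref{mean}, and $\iota,\Theta$ from Proposition \ref{ext}. Then
$$\Theta\alpha:C_b^{[2,d]}(\K)\to C_b^{[2,d]}(G),\qquad
\beta w^*\iota^*:C_b^{[1,d]}(G)\to C_b^{[1,d]}(\K)$$
are morphisms, and
$\beta w^*\iota^*\Theta\alpha=\beta w^*\rho^*\alpha=\beta\alpha=1$. \qed

\noindent{\it Proof of Th 1}.
The bar construction of $G$ is countable, so $G\preceq\K$ by Proposition
\ref{upper}. By Proposition \ref{lower}, $\K\preceq G$. Apply (\ref{self}) and
Lemma \ref{pel}. \qed

\noindent{\it Proof of Cor 1}.
Let $E_0$ be a countable dense $\Q$-subspace of $E$, and $\Lambda$ the set of its
vectors of norm at most one. Define a countable $\Delta$-complex $X$ as follows.
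It has one simplex in each dimension less than $n$, and an $n$-simplex $[u]$ for
each $u\in\Lambda$. Whenever $u,v,u+v\in\Lambda$, it has an $(n+1)$-simplex with
faces $[u],[u+v],[v],[0],\dots,[0]$, in this order. Evaluation on $\Lambda$
defines a bounded map $j:E^*\to Z^n_b(X)$.

Conversely, let $c\in Z^n_b(X)$ and put $f(u)=c([u])-c([0])$. Subtract the
cocycle relation for $(0,0)$ from that for $(u,v)$. We get $f(u+v)=f(u)+f(v)$
whenever $u,v,u+v\in\Lambda$. So $f(u)=kf(u/k)$ for all positive integers $k$,
and this formula extends $f$ to a $\Q$-linear map on $E_0$ of norm at most
$2\|c\|$. Thus $f\in E^*$. Coboundaries in degree $n$ are constant functions, so
we have defined a bounded map $H^n_b(X)\to E^*$. It sends the class of $j(f)$ to
$f$.

Take $d>n$, and take $\alpha,\beta$ from Proposition \ref{lower}. The composition
$$E^*\xrightarrow{\ j\ }Z^n_b(X)\xrightarrow{\ \alpha\ }H^n_b(G)
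\xrightarrow{\ \beta\ }H^n_b(X)\longrightarrow E^*$$
is the identity. \qed

\noindent{\it Proof of Th 2}.
For $c\in C^2_b(G)$, in the notation of the bar construction, put
$$\tau c(g)=\sum_{j\ge0}2^{-j-1}c\big(g^{2^j},g^{2^j}\big).$$
If $c=\delta f$ with $f$ bounded, the sum telescopes to $f(g)$. Hence
$1-\delta\tau$ is a bounded projection of $Z^2_b(G)$ with kernel
$\delta C^1_b(G)$. This recovers the known fact \cite{MM} that $H^2_b(G)$ is a
Banach space, and shows that it is a retract of $Z^2_b(G)$.

By Th 1, $Z^2_b(G)\cong Z^2_b(\K)$. The latter is the $\ell^\infty$-sum of the
cocycle spaces of the components of $\K$. Each of these is a subspace of some
$\ell^\infty_m$ defined by rational equations. So $Z^2_b(\K)$, and with it
$H^2_b(G)$, is a retract of $\J$.

On the other hand, $\J$ is the dual of the separable space
$(\bigoplus_kE_k^*)_{\ell^1}$. By Cor 1 it is a retract of $H^2_b(G)$. Since
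$\J\cong\ell^\infty(\J)$, Lemma \ref{pel} gives $H^2_b(G)\cong\J$. \qed

\noindent{\it Proof of Cor 2}.
P. Enflo \cite{E} constructed a separable reflexive space without the
approximation property. By Cor 1 it is isomorphic to a complemented subspace of
$H^2_b(G)$. The approximation property passes to complemented subspaces, and it
holds for the continuous functions on a compact Hausdorff space, in particular
for $\ell^\infty$. \qed

\section{Change of degree and proof of Th 3}

It remains to compare different degrees of $\K$. Below, a complex with three
terms is considered without regard to the numbering of its terms.

\begin{Lemma}\label{shift}
Let $X$ be a countable $\Delta$-complex and $k,l\ge2$. There is a countable
$\Delta$-complex $Y$ such that $C_b^{[k,k+2]}(X)$ is a retract of
$C_b^{[l,l+2]}(Y)$.
\end{Lemma}

\pf We use integer chains and the method of acyclic models. Let $D(X)$ be the
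chain complex with $D_{l+i}(X)=C_{k+i}(X;\Z)$ for $i=0,1,2$, and zero in other
degrees. Let $L(X)$ be the simplicial abelian group which corresponds to $D(X)$
under the Dold--Kan correspondence. Its $m$-simplices are the chain maps
$h:C_*(\Delta^m;\Z)\to D(X)$, and its homotopy groups are the homology groups of
$D(X)$. We view $L(X)$ as a $\Delta$-complex by forgetting degeneracies, which
does not change its homology. The formula $\epsilon(h)=h([\Delta^m])$ defines a
chain map $\epsilon:C_*(L(X))\to D(X)$, natural in $X$.

For $m=k+1$ or $k+2$, the complex $D(\Delta^m)$ has homology only in degree $l$.
So $L(\Delta^m)$ is an Eilenberg--MacLane space with its homotopy group in degree
$l\ge2$. By the Hurewicz theorem, $\epsilon$ induces an isomorphism on $H_l$, and
$H_{l+1}(L(\Delta^m))=0$.

We construct a natural chain map $s:D(X)\to C_*(L(X))$ with $\epsilon s=1$. By
naturality it suffices to define $s$ on the top simplex $\sigma_m$ of $\Delta^m$,
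for $m=k,k+1,k+2$. Let $h$ be the $l$-simplex of $L(\Delta^k)$ with
$\epsilon(h)=\sigma_k$, and $h_0$ the zero $l$-simplex. Put $s(\sigma_k)=h-h_0$;
this is a cycle. For $m=k+1$ and then for $m=k+2$, the chain
$s(\partial\sigma_m)$ is a cycle. It is a boundary by the preceding paragraph; in
the first case we use that its image under $\epsilon$ is the boundary
$\partial\sigma_m$. Let $s(\sigma_m)$ be any chain which it bounds. Then
$\epsilon s(\sigma_m)-\sigma_m$ is a cycle and a multiple of $\sigma_m$, so it is
zero.

Each of the three model chains is finite. Hence $s$ is bounded for the
$\ell^1$-norms. Let $Y\subset L(X)$ be the subcomplex generated by the supports
of the chains $s(\sigma)$, where $\sigma$ is a simplex of $X$ of dimension $k$,
$k+1$ or $k+2$. Every simplex of $Y$ is the image of one of finitely many
simplices of the models. Hence $\epsilon$ is bounded on $Y$. The duals of
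$\epsilon$ and $s$ give the retraction. \qed

\noindent{\it Proof of Th 3}.
Let $k,l\ge2$, and take $d\ge\max(k,l)+2$. By Lemma \ref{shift} and Proposition
\ref{upper}, each of $C_b^{[k,k+2]}(\K)$ and $C_b^{[l,l+2]}(\K)$ is a retract of
the other. By (\ref{self}) and Lemma \ref{pel} they are isomorphic. Taking the
cohomology of the middle terms, with $k=n-1$ and $l=2$, we get
$H^n_b(\K)\cong H^3_b(\K)$. Finally, Th 1 with $d=n+1$ gives
$H^n_b(G)\cong H^n_b(\K)$. \qed

\end{document}
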